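\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[textwidth=15cm,hcentering]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{theo*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cons}[theo]{Construction}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\MT}{\mathbf{MT}(\mathbb{Z})}
\newcommand{\BM}{H^{\mathrm{BM}}}
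\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\gr}{\on{gr}}
\newcommand{\rk}{\on{rk}}
\newcommand{\ad}{\on{ad}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Conf}{\on{Conf}}

\title{On mixed Tate motives in the higher genus gravity operad}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hodge realization of every mixed Tate motive over $\Z$ occurs in the cohomology of moduli spaces of smooth curves. Up to a Tate twist, it is a subquotient of $H^{n+3}(\M_{2,n})$ for all large $n$. Up to tensoring with a pure Hodge structure, it is a subquotient of $H^{3g-3}(\M_g)$ for all large $g$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The homology groups of the moduli spaces $\M_{0,n}$ assemble, after a shift, into Getzler's gravity operad \cite{Get95}. Its compositions are dual to residues along the boundary of the Deligne--Mumford compactification. Getzler and Kapranov \cite{GK98} extended the construction to the spaces $\M_{g,n}$ in all genera. Each component of the resulting modular operad carries a mixed Hodge structure.

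In genus zero these Hodge structures are pure. Dupont and Horel \cite{DH18} let the Grothendieck--Teichm\"uller group act on a chain model of the gravity operad, which thereby becomes an operad in mixed Tate motives over $\Z$. They deduce formality from the fact that the unipotent part of the group acts trivially on homology. The extensions between Tate motives, and the multiple zeta values that measure them, are thus invisible in $H^*(\M_{0,n})$. To see them one has to pass to relative cohomology, as in \cite{GM04}. In genus one the cohomology is still a direct sum of pure Hodge structures (Remark \ref{rem: genus one}).

In higher genus, the Getzler--Kapranov model has produced a great deal of information on the graded pieces of the weight filtration, see for instance \cite{CGP21,PW21,PW24,CLPW24,CLPW25}. These computations do not say how the graded pieces are glued together. We show that all extensions of Tate motives over $\Z$ take part in the gluing.

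\begin{theo*}
Let $M$ be a mixed Tate motive over $\Z$, viewed as a rational mixed Hodge structure.
\begin{enumerate}
\item For all sufficiently large $n$, a Tate twist of $M$ is a subquotient of $H^{n+3}(\M_{2,n})$.
\item For all sufficiently large $g$, there is a non-zero pure Hodge structure $S$ such that $M\otimes S$ is a subquotient of $H^{3g-3}(\M_g)$.
\end{enumerate}
\end{theo*}

These are Theorems \ref{theo: genus two} and \ref{theo: unmarked}. It follows that $H^{3g-3}(\M_g)$ is not a direct sum of pure Hodge structures when $g$ is large, and that the length of its socle filtration tends to infinity with $g$. It also follows that the Tannakian category generated by the groups $H^*(\M_g)$, or by the groups $H^*(\M_{2,n})$, contains all mixed Tate motives over $\Z$. In this sense the motivic Galois group acts faithfully on the homology of the gravity operad as soon as genus two is included. The unipotent radical of this group is that of the Grothendieck--Teichm\"uller group, by the recent proof of the Deligne--Drinfeld conjecture \cite{OAI26,Wil26}, which we do not use. We only treat the Hodge realization, and the factor $S$ that we obtain in (2) is not of Tate type.

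We do not know of an earlier proof that the mixed Hodge structure of some $\M_g$ fails to split. The closest results concern abelian varieties. Extensions of one Tate motive by another were studied by Harder in Eisenstein cohomology \cite{Har93}, by Hain in the cohomology of $\mathcal{A}_3$ \cite{Hai02}, and by Looijenga in the cohomology of Satake compactifications \cite{Loo17}. The motivic Lie algebra is also known to embed in the weight zero cohomology with compact support of $\M_g$ \cite{CGP21} and in the cohomology of general linear groups \cite{BPP26}. There it appears as a space of classes, whereas for us it is a Lie algebra of operators that change the weight.

The proof of (1) starts from the fibration $\M_{2,n}\to\M_2$. The homology of its fibres is related to the ring of functions on the space of representations of a surface group in a free pro-unipotent group. When the curve degenerates into two thrice-punctured lines, this ring becomes a mixed Tate motive, and Brown's theorem \cite{Bro12} makes the Galois action on it faithful. The difficulty is that only the coinvariants under three Dehn twists contribute to the total space. We do not compute these coinvariants. Instead we pass to an associated graded object, where the Dehn twists become linear. There, every non-zero Galois operator has rank at least a constant times $3^n$, while the obstruction to going back has dimension $o(3^n)$. To prove (2), we attach the marked points to an auxiliary curve whose moduli space carries holomorphic forms of top degree, and show that this gravity composition loses no information.

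\subsection*{Notations and conventions}

Homology has rational coefficients, and moduli spaces are stacks. The Borel--Moore homology $\BM_q(X)$ is the dual of $H^q_c(X)$ and has weights $\leq 0$. We put
\[B_{g,n}=\BM_{3g-3+n}(\M_{g,n})\cong H^{3g-3+n}(\M_{g,n})(3g-3+n).\]
For a partition $\lambda$, we write $S^\lambda$ for the Schur functor, $[\lambda]$ for the Specht module and $V_\lambda$ for the irreducible representation of $\mathfrak{sp}_4$. Paths are composed from left to right.

\section{Mixed Tate motives}

\subsection{Recollections}\label{sec: recollections}

If $E$ is an iterated extension of Hodge structures $\Q(k)$, we put $\omega_kE=\Hom(\Q(k),\gr^W_{-2k}E)$ and $\omega E=\bigoplus_k\omega_kE$. We call $k$ the \emph{Tate degree}. We use the following results.

\begin{enumerate}
\item The functor $\omega$ identifies the category $\MT$ of mixed Tate motives over $\Z$ with that of finite-dimensional graded modules over a free Lie algebra $\fu$, which has one generator in each odd degree $\geq 3$. The Hodge realization is fully faithful, and its essential image is stable under subquotients \cite[\S\S 1--2]{DG05}. We identify $\MT$ with this image.
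\item Number the punctures of $\mathbb{P}^1-\{0,1,\infty\}$ by $e=1,2,3$, and let $v_e$ be standard tangential base points. The unipotent fundamental groupoid on the $v_e$ is a pro-object of $\MT$. After applying $\omega$, there is a unique path $1_{ef}$ of Tate degree $0$ from $v_e$ to $v_f$. Let $a_e$ be the logarithm of the local monodromy at $v_e$, transported to $v_3$ along this path. Then $a_1+a_2+a_3=0$. An element $\sigma\in\fu_w$ acts by a derivation that kills the local monodromy at each $v_e$ and satisfies
\[\sigma(1_{3e})=\psi_\sigma(a_3,a_e)\,1_{3e}\qquad(e=1,2),\]
where $\psi_\sigma$ is a homogeneous Lie polynomial of degree $w$ \cite[\S\S 4--5]{DG05}.
\item The linear map $\sigma\mapsto\psi_\sigma$ is injective \cite{Bro12}.
\end{enumerate}

Let $U=\bigoplus_jU_j$ be the enveloping algebra of $\fu$, and let $\mathsf{U}_k$ be the motive corresponding to the module $U/U_{>k}$.

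\begin{lemm}\label{lemm: universal}
Every object of $\MT$ has a Tate twist that is a subquotient of some $\mathsf{U}_k$.
\end{lemm}

\begin{proof}
Suppose that $\omega M$ is generated by elements of degrees $d_1,\ldots,d_r$. Every large integer is a sum of threes and fives. For $d$ large we may therefore find words $w_i\in U_{d_i+d}$ in the generators that end with pairwise different letters. The left ideal $\sum Uw_i$ is free on the $w_i$, so it surjects onto $\omega(M(d))$. This surjection vanishes in large degrees.
\end{proof}

\subsection{Generation in weight zero}

\begin{defi}
Let $E$ be a mixed Hodge structure with weights $\leq 0$. We denote by $E^\natural$ the smallest subobject of $E$ such that $\gr_0^WE^\natural=\gr_0^WE$.
\end{defi}

It exists because $\gr^W_0$ is exact. If $E$ lies in $\MT$, then $\omega E^\natural=U\cdot\omega_0E$.

\begin{lemm}\label{lemm: natural}
\begin{enumerate}
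\item A morphism $E\to E'$ maps $E^\natural$ into $E'^\natural$. It maps it onto $E'^\natural$ if it is surjective on $\gr_0^W$.
\item Let $S$ be pure of weight $r$. A subobject $J\subset S\otimes E$ with $\gr_r^WJ=S\otimes\gr_0^WE$ contains $S\otimes E^\natural$.
\end{enumerate}
\end{lemm}

\begin{proof}
By minimality, every morphism from $E^\natural$ to an object with negative weights is zero. We apply this to $E'/E'^\natural$ and to $S^\vee\otimes((S\otimes E)/J)$. The surjectivity follows from the minimality of $E'^\natural$.
\end{proof}

\begin{lemm}\label{lemm: separating}
Let $Q\in\MT$ have weights $\leq0$. Assume that for all $j\leq k$, every non-zero $u\in U_j$ induces a map $\omega_0Q\to\omega_jQ$ of rank at least $\dim U_j$. Then $\mathsf{U}_k$ is a subquotient of $Q^\natural$.
\end{lemm}

\begin{proof}
We use a classical argument on locally dependent operators. Choose $\xi\in\omega_0Q$ generic, so that $\dim U_j\xi$ is maximal for every $j\leq k$. Suppose that $u\xi=0$ with $0\neq u\in U_j$. If there were a vector $\xi'$ with $u\xi'\notin U_j\xi$, then $U_j(\xi+\epsilon\xi')$ would have larger dimension for small $\epsilon\neq0$. Hence $u$ has rank at most $\dim U_j\xi<\dim U_j$, a contradiction. So the annihilator of $\xi$ lies in $U_{>k}$, and $U\xi$ surjects onto $U/U_{>k}$.
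\end{proof}

\section{The representation model}

\subsection{Definition}

Let $\ff$ be the free Lie algebra on a finite-dimensional vector space $\ff_1$, with completion $\hat\ff$ and graded dual $\ff^*$. For a pro-nilpotent Lie algebra $\fp$, we denote by $\RR(\fp)$ the coordinate ring of $\Hom(\fp,\hat\ff)$. It is the quotient of $\Sym(\fp\otimes\ff^*)$ by the relations that express compatibility with brackets. The grading of $\ff^*$ induces a grading $\RR=\bigoplus\RR_n$, which we call \emph{arity}. Conjugation by the generators of $\ff$ gives maps $\RR_n\to\RR_{n-1}\otimes\ff_1^*$, whose kernels form the ring of invariants $\RR^\ff$. Both $\RR_n$ and $\RR_n^\ff$ are obtained from a nilpotent quotient of $\fp$ by tensor operations, kernels and cokernels. They therefore commute with exact tensor functors.

For a representation $E$ of $\Sigma_n$, we put
\[\langle E\rangle=(E\otimes\sgn\otimes(\ff_1^*)^{\otimes n})_{\Sigma_n}.\]
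Let $C$ be a smooth projective curve of genus two and $P$ a point of $C$. From now on $\fp$ is the Malcev Lie algebra of $\pi_1(C,P)$, with its mixed Hodge structure \cite{Hai87}. Let $I_n$ be the image of the restriction map
\[\BM_n(\Conf_n(C))\to\BM_n(\Conf_n(C-P))\]
between the homology groups of ordered configuration spaces. By isotopy, the kernel of this map does not depend on $P$. Hence $I_n$ defines an admissible variation of mixed Hodge structure on $\M_2$. The next proposition is a variant of results of Moriyama \cite{Mor07}, see also \cite{GH22,LS}.

\begin{prop}\label{prop: representations}
There are isomorphisms of variations of mixed Hodge structure on $\M_{2,1}$
\[\langle\BM_n(\Conf_n(C-P))\rangle\cong\RR_n(\fp),\qquad\langle I_n\rangle\cong\RR_n(\fp)^\ff.\]
\end{prop}

\begin{proof}
The group $\BM_n(\Conf_n(C-P))$ is the homology of $C^n$ relative to the locus where two coordinates agree or one of them equals $P$. The cross product makes the sum of the left-hand sides of the first formula into a commutative algebra. A loop $\ell$ and a word $w\in(\ff_1^*)^{\otimes m}$ define an element $[\ell|w]$ of this algebra, namely the image of the simplex $t_1\leq\cdots\leq t_m$ under $\ell^{\times m}$, tensored with $w$. Subdividing simplices gives the shuffle formula for $[\ell|w][\ell|w']$ and the deconcatenation formula for $[\ell\ell'|w]$. These are the relations that define the coordinate ring of $\Hom(\pi_1,\exp\hat\ff)$, if $[\ell|w]$ is read as the coefficient of $w$ in the image of $\ell$. We thus get a natural map from $\RR(\fp)$ to our algebra.

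For a wedge of circles the analogous map is bijective, since the configuration spaces are disjoint unions of products of open simplices. Now write $C$ as a wedge of four circles with a disk attached along a relator $\ell_0$, and filter by the number of points in the open disk. Sweep out this disk by the loops of a null-homotopy of $\ell_0$. The configuration space of $m\geq1$ points in the disk has no Borel--Moore homology in degrees $\leq m$. Its homology in degree $m+1$ is spanned by the Fox--Neuwirth cells in which all points lie on one of these loops, and the boundary of such a cell is a simplex on $\ell_0$. Attaching the disk therefore divides by the ideal generated by the $[\ell_0|w]$ with $m\geq1$. The same holds for $\RR$, so our map is bijective.

By Beilinson's theorem \cite[\S3]{DG05}, the linear map $\ell\mapsto[\ell|w]$ is a morphism of mixed Hodge structures on the completed group algebra. Both sides are thus quotients of the same mixed Hodge structure, which proves the first formula.

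Finally, $I_n$ is the kernel of the connecting map to $n$ copies of $\BM_{n-1}(\Conf_{n-1}(C-P))$. This map is a derivation. On $[\ell|w]$ it is the difference between removing the first and the last letter of $w$, which is infinitesimal conjugation.
\end{proof}

\subsection{Degeneration to the theta curve}

Let $C_0$ be the stable curve made of two projective lines meeting in three nodes. Its automorphism group $G$ has order $12$, and we let $\chi$ be the signature of its action on the nodes. We work in a $G$-equivariant chart of $\Mb_2$ centred at $C_0$, with smoothing parameters $q_1,q_2,q_3$. A tangent vector with non-zero coordinates defines an exact tensor functor $\VV\mapsto\VV_{\lim}$, from admissible variations with unipotent monodromy to mixed Hodge structures. The logarithms of the three Dehn twists are commuting morphisms $N_e:\VV_{\lim}(1)\to\VV_{\lim}$. We denote by $H_p(N;\VV)$ the homology of their Koszul complex, whose terms are $\wedge^p\Q^3\otimes\VV_{\lim}(p)$.

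The subobjects $(W_{-l}\VV)_{\lim}$ form a decreasing filtration, which we call the \emph{length} filtration. On $\fp$ it is the lower central series. The symbol $\gr$ without superscript always refers to it.

We take for $P$ a section through a smooth point of the first component of $C_0$. The limit of $\RR(\fp)^\ff$ does not depend on this point, so we may replace it by a tangential base point. The next proposition is the Hodge counterpart of a theorem of Ihara and Nakamura \cite{IN97}. For the Tate curve, see \cite{HM20}.

\begin{prop}\label{prop: limit}
For a suitable tangent vector, the Lie algebra $\fp_{\lim}$ based at $v_3$ is a pro-object of $\MT$. The Lie algebra $\omega\fp_{\lim}$ has generators $a_1,a_2$ of Tate degree $1$ and $b_1,b_2$ of Tate degree $0$. If $a_3=-a_1-a_2$ and $\sigma\in\fu_w$, then for $e=1,2$ we have
\begin{align*}
\sigma(a_e)&=[\psi_\sigma(a_3,a_e),a_e],\\
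\sigma(\exp b_e)\exp(-b_e)&=\psi_\sigma(a_3,a_e)-(-1)^w\psi_\sigma(\exp(\ad b_e)a_3,a_e).
\end{align*}
\end{prop}

\begin{proof}
The smooth locus of $C_0$ consists of two copies of $\mathbb{P}^1-\{0,1,\infty\}$, and we use primes for the second one. Their unipotent path torsors map to the limit path torsors by morphisms of mixed Hodge structures. Indeed, in Beilinson's description the latter are computed by nearby cycles on powers of $C_0$, and these maps are dual to restrictions to open sets where the family is smooth. By composing with path torsors of the two components, we may allow the tangential base points $v_e$ and $v'_e$.

Consider the paths from $v_e$ to $v'_e$ that conjugate the local monodromy at $v_e$ into the inverse of the one at $v'_e$. They are cut out by morphisms of mixed Hodge structures. They include the path across the $e$-th neck, so they form a torsor under the centralizer of $a_e$. This centralizer is $\Q a_e\cong\Q(1)$. To see this, recall that the enveloping algebra of $\gr\fp$ is defined by the single relation $[a_1,b_1]+[a_2,b_2]=0$ \cite{Lab70}. It has a basis of words avoiding $b_2a_2$, so only polynomials in $a_1$ commute with $a_1$, and the other cases follow by symplectic symmetry.

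Our torsor thus has a class in $\on{Ext}^1(\Q(0),\Q(1))=\C^\times\otimes\Q$. Multiplying the $e$-th coordinate of the tangent vector by $z$ multiplies this class by $z^{\pm1}$ and does not change the other two. We choose the tangent vector so that all three classes are trivial, and we get paths $c_e$ that are rational of type $(0,0)$.

By van Kampen's theorem, the limit groupoid is generated by the two groupoids of \S\ref{sec: recollections} and the $c_e$. Hence it lies in pro-$\MT$, and $\sigma(c_e)=0$. We put
\[\exp b_e=1_{3e}\,c_e\,(1'_{3e})^{-1}c_3^{-1}.\]
When transported to $v_3$ along $c_3$, the element $a'_3$ becomes $-a_3$ and $a'_e$ becomes $-\exp(-\ad b_e)a_e$. The formulas now follow from the Leibniz rule.
\end{proof}

Taking $\dim\ff_1=n$ in Proposition \ref{prop: representations}, we see that $(I_n)_{\lim}$ lies in $\MT$. \emph{From now on $\ff_1$ has dimension $3$.}

\subsection{The graded model}\label{sec: graded}

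Let $H$ be the symplectic vector space with basis $a_1,a_2,b_1,b_2$. The ring $R=\RR(\gr\omega\fp_{\lim})$ is the coordinate ring of the scheme
\[\{(a_1,a_2,b_1,b_2)\in\hat\ff^4\ :\ [a_1,b_1]+[a_2,b_2]=0\},\]
and by exactness $\gr\omega\langle I_n\rangle_{\lim}=R_n^\ff$. The length of a function is its polynomial degree, and its Tate degree is its degree in $(a_1,a_2)$. We write $R^k$ for the part of Tate degree $k$. The length of a non-zero homogeneous function is at most its arity.

The Lie algebra $\mathfrak{sp}(H)=\fn^-\oplus\fl\oplus\fn^+$ acts on $R$. Here $\fl=\mathfrak{gl}_2$ preserves the Tate degree, $\fn^-$ raises it by $1$ and $\fn^+$ lowers it by $1$. We take the roots of $\fn^+$ to be positive. By the Picard--Lefschetz formula, $N_e$ acts on $H$ as $v\mapsto\pm\langle v,a_e\rangle a_e$, and these three operators form a basis of $\fn^-$. The associated graded of the Koszul complex of the $N_e$ therefore computes the homology of $\fn^-$.

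By Proposition \ref{prop: limit}, an element $\sigma\in\fu_w$ raises the length by at least $2\lfloor w/2\rfloor$. We denote by $\bar\sigma$ the induced derivation of $R$. It satisfies
\begin{equation}\label{eqn: symbol}
\bar\sigma(b_1)=
\begin{cases}
2\psi_\sigma(a_3,a_1)&\text{if $w$ is odd,}\\
-\frac{d}{d\epsilon}\big|_{\epsilon=0}\,\psi_\sigma(a_3+\epsilon[b_1,a_3],a_1)&\text{if $w$ is even.}
\end{cases}
\end{equation}

The ring $R^0$ is the polynomial ring of functions of $(b_1,b_2)$. We put $A=(R^0)^\ff$. By the Poincar\'e--Birkhoff--Witt theorem $\dim R^0_n=(n+1)3^n$, so that
\begin{equation}\label{eqn: size of A}
\dim A_n\geq(n+1)3^n-3\cdot n3^{n-1}=3^n.
\end{equation}
The group $G$ acts on $A$ through its linear action on the span of $b_1$ and $b_2$, which is the homology of the dual graph of $C_0$. This action is faithful, already in arity one.

\section{Two estimates}

\subsection{A test family of representations}

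\begin{cons}
Put $\theta=[b_1,b_2]$. By the Jacobi identity, the elements
\[a_1=[\theta,b_2],\qquad a_2=-[\theta,b_1]\]
satisfy the equation that defines $R$. We let $\tau:R\to R^0$ be the corresponding ring homomorphism. It is the identity on $R^0$, it preserves arity, and it raises the length of an element of $R^k$ by $2k$.
\end{cons}

\begin{lemm}\label{lemm: independence}
Let $\sigma_1,\ldots,\sigma_r$ be linearly independent homogeneous elements of $\fu$. There exist $f_1,\ldots,f_r\in A^G$, homogeneous for the arity, such that $\det(\tau\bar\sigma_if_j)\neq0$.
\end{lemm}

\begin{proof}
Let $x,y\in\ff_1$ be independent, and let $\mathfrak{g}$ be the Lie algebra that they generate. For $0\neq\sigma\in\fu_w$, let $\delta_\sigma\in\mathfrak{g}$ be the value of \eqref{eqn: symbol} at the point $(b_1,b_2)=(x,y)$ of the test family. We claim that $\delta_\sigma\notin[x,\mathfrak{g}]$.

The derived algebra $\mathfrak{g}'$ is free, and its abelianization is $\Q[X,Y]\theta$ with $X=\ad x$ and $Y=\ad y$. The $j$-th quotient of its lower central series embeds in $\Q[X_1,Y_1,\ldots,X_j,Y_j]$. There $\ad x$ acts as multiplication by $\sum X_i$, hence injectively. The element $\delta_\sigma$ lies in the $w$-th term of this series. If it lies in $[x,\mathfrak{g}]$, its class $F$ is therefore divisible by $X_1+\cdots+X_w$.

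For $J\subset\{1,\ldots,w\}$, let $c_J$ be the coefficient in $\psi_\sigma$ of the word that has the first variable exactly in the positions $J$. The polynomials
\[m_J=\prod_{i\in J}(Y_i-X_i)\prod_{i\notin J}(-Y_i)\]
are linearly independent, and multilinear in the pairs $(X_i,Y_i)$. If $w$ is odd, then $F=2\sum c_Jm_J$. The factors of a non-zero multihomogeneous polynomial are multihomogeneous, so divisibility forces $F=0$. If $w$ is even, then
\[F=-\sum_iX_iF_i,\qquad F_i=\sum_{J\ni i}c_Jm_J.\]
Suppose that $F=-(\sum X_i)F'$. Then $F'$ has total degree $w$ and degree at most one in each pair, so it is multilinear. Comparing multidegrees gives $F_i=F'$ for all $i$. Hence $c_J=0$ unless $J$ is empty or full. In both cases the Lie polynomial $\psi_\sigma$ vanishes, which contradicts Brown's theorem. This proves the claim. Since $\delta_\sigma$ has degree $3w$ or $3w+1$, the $\delta_{\sigma_i}$ are linearly independent modulo $[x,\mathfrak{g}]$.

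Write $|\cdot|$ for the projection from the tensor algebra to cyclic words. The coefficients of $|b_1^{m+1}|$ belong to $A$, and their derivatives along a vector with first component $\delta$ are the coefficients of $(m+1)|x^m\delta|$. Suppose that $\delta\in\mathfrak{g}'$ and that $|x^m\delta|=0$ for some $m$ larger than the degree of $\delta$. Then $\delta$ vanishes modulo moving letters $x$ from one end of a word to the other. So $\delta$ is a commutator with $x$ in the enveloping algebra of $\mathfrak{g}$. As $\mathfrak{g}$ is an equivariant direct summand of this algebra, $\delta\in[x,\mathfrak{g}]$.

It follows that the derivations $\tau\bar\sigma_i:A\to R^0$ are linearly independent at one point, hence over the fraction field of $R^0$. They remain so on $A^G$, because $A$ is integral over $A^G$.
\end{proof}

\subsection{A lower bound}

We need two explicit invariants. For $v\in\hat\ff$, let $v'\in\ff_1$ and $v''\in\wedge^2\ff_1$ be its first two components. Let $s$ be a coordinate of $b_1'\wedge b_2'$. Fix a non-zero linear form $\varepsilon$ on $\ff_1$, and put
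\[t=v'\wedge v''\in\wedge^3\ff_1\cong\Q,\qquad\text{where }v=\varepsilon(b_2')b_1-\varepsilon(b_1')b_2.\]
Then $s$ and $t$ are non-zero elements of $A$. The function $s$ has length $2$ and arity $2$, and $t$ has length $4$ and arity $5$. They span characters of $\fl$ of weights $\varpi=(1,1)$ and $2\varpi$, so $s^2$ and $t$ are $G$-invariant. Since length cannot exceed arity, we have
\begin{equation}\label{eqn: s and t}
\bar\sigma s=\bar\sigma t=0,\qquad\tau(\fn^-s)=\tau(\fn^-t)=0.
\end{equation}

The map $\tau$ does not vanish on $\fn^-R$. The next lemma shows that it can nevertheless detect coinvariants.

\begin{lemm}\label{lemm: Casimir}
Let $\eta\in R^k$. Put $h=k(k+2)$ and $\mu_i=s^{10i}t^{4(h-i)}\in A^G_{20h}$. If $\mu_i\eta\in\fn^-R$ for all $0\leq i\leq h$, then $\tau\eta=0$.
\end{lemm}

\begin{proof}
The hypothesis is stable under $\fl$. We may thus assume that $\eta$ is $\fl$-isotypic, say of highest weight $\nu$. Then $\mu_i\eta$ is isotypic of highest weight $\nu_i=\nu+(8h+2i)\varpi$.

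Let $N^e$ be the basis of $\fn^+$ dual to the basis $N_e$ of $\fn^-$. The Casimir element can be written
\[\Omega=\Omega_\fl+2\sum_eN_eN^e,\]
with $\Omega_\fl$ central in the enveloping algebra of $\fl$. Put $c(\lambda)=(\lambda,\lambda+2\rho)$, where $\rho$ is the half-sum of the positive roots. Then $\Omega$ acts on $V_\lambda$ by $c(\lambda)$, and $\Omega_\fl$ acts by the same scalar on the $\fl$-module of highest weight $\lambda$.

Consider a non-zero component of $\mu_i\eta$ in a copy of $V_\lambda$. It lies in the image of the $\fn^+$-invariants under $\Sym^j\fn^-$, for some $j$. We have $j\geq1$ by hypothesis, and $j\leq k$ because Tate degrees are non-negative. Hence $\lambda=\nu_i+\kappa$, where $\kappa=(\kappa_1,\kappa_2)$ has non-negative entries with sum $2j$. There are $h$ such pairs $\kappa$, and the product of the corresponding operators $\Omega-c(\nu_i+\kappa)$ kills $\mu_i\eta$.

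In $R[1/st]$ we have $N^e\mu_i=0$ and $N_e(\mu_i)/\mu_i=i\ell_e+\ell'_e$, where $\ell_e$ and $\ell'_e$ do not depend on $i$. Dividing by $\mu_i$, we get
\[\prod_\kappa\Big(2\sum_e(N_e+i\ell_e+\ell'_e)N^e-2(\nu_i+\rho,\kappa)-(\kappa,\kappa)\Big)\eta=0.\]
The left-hand side is a polynomial in $i$ of degree at most $h$, and it vanishes at $h+1$ points. Its coefficient of $i^h$ is therefore zero:
\[\prod_\kappa\Big(2\sum_e\ell_eN^e-4(\varpi,\kappa)\Big)\eta=0.\]
We apply $\tau$, with values in the domain $R^0[1/st]$. By \eqref{eqn: s and t} it kills the $\ell_e$. Since $(\varpi,\kappa)\neq0$, we obtain $\tau\eta=0$.
\end{proof}

Fix $k$ and a homogeneous basis $\sigma_1,\ldots,\sigma_r$ of $\fu_{\leq k}$. Write a non-zero $u\in U_k$ as $\sum c_\alpha\sigma^\alpha$ in terms of ordered monomials. To a monomial we attach the sum of the numbers $2\lfloor w/2\rfloor$, where $w$ runs over the degrees of its factors. Let $l(u)$ be the smallest value that occurs in $u$. Then $u$ raises the length by at least $l(u)$. The induced operator on $R$ is $\bar u=\sum c_\alpha\bar\sigma^\alpha$, where only the monomials that achieve this value are kept.

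\begin{prop}\label{prop: lower}
For each $k$ there is a constant $c>0$ with the following property. For all large $n$ and all non-zero $u\in U_k$, the map $\bar u:A_n^\chi\to R/\fn^-R$ has rank at least $c\,3^n$.
\end{prop}

\begin{proof}
Let $f_1,\ldots,f_r$ be as in Lemma \ref{lemm: independence}, and let $e_\chi$ be the projector onto the $\chi$-isotypic part. By Dedekind's lemma there are homogeneous $y_1,\ldots,y_{12}\in A$ with $\det(gy_j)_{g,j}\neq0$. Thus an element $\phi\in A$ is zero as soon as all $e_\chi(y_j\phi)$ are zero.

The arities of $s^2$ and $t$ are coprime. For each $j$ and each multi-index $\beta$ with $|\beta|\leq k$, we can therefore choose a monomial $\pi_{\beta j}$ in $s^2$ and $t$ such that all products $\pi_{\beta j}f^\beta y_j$ have the same arity $d$. For $\phi\in A_{n-d-20h}$, the elements
\[\xi_{i\beta j}=\mu_i\,\pi_{\beta j}\,f^\beta e_\chi(y_j\phi)\qquad(0\leq i\leq h)\]
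lie in $A_n^\chi$. None of these choices depends on $u$ or $n$. By \eqref{eqn: size of A}, it suffices to prove that $\phi=0$ if all the $\bar u\xi_{i\beta j}$ lie in $\fn^-R$.

By \eqref{eqn: s and t}, $\bar u$ commutes with multiplication by $s$ and $t$. Lemma \ref{lemm: Casimir} then gives $\tau\bar u(f^\beta e_\chi(y_j\phi))=0$ for all $\beta$ and $j$. Let $m\leq k$ be the largest number of factors of a monomial kept in $\bar u$, and let $F\neq0$ be the commutative polynomial formed by these terms of order $m$. Let $f$ be a linear combination of $f_1,\ldots,f_r$. The $m$-fold commutator of $\bar u$ with multiplication by $f$ is multiplication by $m!\,F(\bar\sigma_1f,\ldots,\bar\sigma_rf)$. Hence
\[F(\tau\bar\sigma_1f,\ldots,\tau\bar\sigma_rf)\cdot e_\chi(y_j\phi)=0\]
in the domain $R^0$. By Lemma \ref{lemm: independence}, the first factor is non-zero for generic $f$. So $e_\chi(y_j\phi)=0$ for all $j$, and $\phi=0$.
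\end{proof}

\subsection{An upper bound}

Let $\mathcal{H}_q$ be the variation on $\M_2$ with fibre $\BM_q(\Conf_n(C))$. We call a sequence \emph{small} if it is $O(3^n(\log n)^a/n)$ for some $a$. The sequence $\dim\ff_n$ is small, and the convolution of two small sequences is small.

\begin{lemm}\label{lemm: necklaces}
The sequence $\sum_l(l+1)^3\dim H^*(\ff;\Sym^l\ff^*)_n$ is small.
\end{lemm}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, $H^*(\ff;\Sym\ff^*)$ is dual to the Hochschild homology of the tensor algebra on $\ff_1$. Its dimension in arity $n$ is twice the number of necklaces, which is $O(3^n/n)$. This takes care of the terms with $l\leq10\log_2n$.

For the other terms, put $d_j=\dim\ff_j$. We have $\prod(1-z^j)^{-d_j}=(1-3z)^{-1}$. It follows that for $0<z<1/3$,
\[\sum_{l,n}2^l\dim(\Sym^l\ff^*)_n\,z^n=\prod_j(1-2z^j)^{-d_j}=O((1-3z)^{-2}).\]
Taking $3z=1-1/n$ gives $\dim(\Sym^l\ff^*)_n=O(2^{-l}n^23^n)$. The cohomology of $\ff$ in a module $E$ is computed by the complex $E\to E\otimes\ff_1^*$, and only $l\leq n$ occurs. The remaining terms therefore add up to $O(n^{-4}3^n)$.
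\end{proof}

\begin{prop}\label{prop: upper}
Fix $k$. The dimension of the part of Tate degree $k$ of
\[\bigoplus_{p\geq1}\bigoplus_qH_p(\fn^-;\gr\omega\langle\mathcal{H}_q\rangle_{\lim})\]
is a small function of $n$.
\end{prop}

\begin{proof}
We use the spectral sequence of the stratification of $C^n$ by diagonals \cite{Get99,Pet20}. It shows that $\bigoplus_q\gr\langle\mathcal{H}_q\rangle$ is a subquotient of the arity $n$ part of the Chevalley--Eilenberg cohomology of $H^*(C)\otimes\ff$, compatibly with weights and with the symplectic group. We filter this complex by the number of factors dual to $H^2(C)\otimes\ff$, and we use the Cauchy formula. We may then replace $\bigoplus_q\gr\omega\langle\mathcal{H}_q\rangle_{\lim}$ by the arity $n$ part of
\[\bigoplus_{\nu,i}S^\nu H\otimes H^*(\ff;S^\nu\ff^*\otimes\wedge^i\ff^*),\]
where the Tate degree of the summand $(\nu,i)$ is shifted by $i$. Only $i\leq k$ contributes.

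Let $V_\lambda$ be a constituent of $S^\nu H$. Then $\lambda_1\leq\nu_1$ and $|\nu|=|\lambda|+2j$, where $j$ is the Tate degree of the highest weight vector. By Kostant's theorem \cite{Kos61}, the groups $H_p(\fn^-;V_\lambda)$ for $p=1,2,3$ sit in Tate degrees
\[j+\lambda_2+1,\qquad j+\lambda_1+2,\qquad j+\lambda_1+\lambda_2+3.\]
A contribution thus requires $j+\lambda_2<k$, which gives $|\nu|-\nu_1\leq2k$.

For $\nu_1=l$ the number of such $\nu$ is bounded. Each has $\dim S^\nu H=O((l+1)^3)$, and $S^\nu\ff^*\otimes\wedge^i\ff^*$ is a direct summand of $\Sym^l\ff^*\otimes(\ff^*)^{\otimes m}$ for some $m\leq3k$. Filtering the second factor by degree, we bound the cohomology of this module by $H^*(\ff;\Sym^l\ff^*)\otimes(\ff^*)^{\otimes m}$. We conclude by Lemma \ref{lemm: necklaces} and convolution.
\end{proof}

\section{The gravity operad in genus two}

\subsection{Localization at the theta curve}

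Let $Y\subset\Mb_{2,n}$ be the fibre of the forgetful map to $\Mb_2$ over $C_0$, and let $j$ be the inclusion of $\M_{2,n}$. We denote by $L_m$ the dual of the local cohomology group $H^m_Y(\Mb_{2,n},j_!\Q)$. Forgetting supports gives a morphism of mixed Hodge structures $B_{2,n}\to L_{n+3}$. The next lemma is essentially contained in \cite{CGP22,BCGY}.

\begin{lemm}\label{lemm: theta}
The morphism $B_{2,n}\to L_{n+3}$ is surjective on $\gr^W_0$.
\end{lemm}

\begin{proof}
It suffices to show that $W_0H^*(\Mb_{2,n}-Y,j_!\Q)=0$. This is the weight zero cohomology of a smooth stack relative to a normal crossing divisor, so it is computed by the complex of strata. That complex is spanned by the stable graphs that do not become the theta graph when the legs are forgotten.

Call an edge \emph{central} if it separates the graph into two parts of genus one. We filter by the number of other edges. The graded complex splits according to the graph $\Gamma$ obtained by contracting all central edges. Such a graph has a unique vertex at which central edges can be inserted: a vertex of genus two, a vertex of genus one on a cycle, or the common vertex of two cycles. Let $T$ be the set of half-edges and legs at this vertex that do not lie on a cycle. Once the two sides are labelled, inserting a path of central edges amounts to choosing a possibly empty chain of subsets of $T$. Our summand is thus obtained from the augmented cochain complex of the poset of all subsets of $T$, by taking coinvariants under a finite group. It is acyclic, since this poset is contractible.
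\end{proof}

Let $\VV$ be an admissible unipotent variation on the complement of $q_1q_2q_3=0$. The costalk at the origin of its extension by zero is the Koszul complex of the $N_e$ on $\VV_{\lim}$, shifted by $3$. This holds in mixed Hodge modules \cite{Sai90}, by taking nearby cycles along one coordinate at a time. Permuting the coordinates introduces the character $\chi$. By proper base change, the Leray spectral sequence of $\M_{2,n}\to\M_2$ therefore gives a $\Sigma_n$-equivariant spectral sequence of mixed Hodge structures
\begin{equation}\label{eqn: Leray}
\on{E}^2_{p,q}=H_p(N;\mathcal{H}_q)^\chi\implies L_{p+q+3}.
\end{equation}

\subsection{Universality}

\begin{theo}\label{theo: genus two}
For each $k$ and all large $n$, the motive $\mathsf{U}_k$ is a subquotient of $B_{2,n}^\natural$. In particular, every object of $\MT$ has a Tate twist that is a subquotient of $H^{n+3}(\M_{2,n})$, for all large $n$.
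\end{theo}

\begin{proof}
Let $K$ be the kernel of the edge map $\on{E}^2_{0,n}\to L_{n+3}$ of \eqref{eqn: Leray}. Recall that $I_n$ is a quotient of $\mathcal{H}_n$, and let $Q$ be the quotient of $H_0(N;I_n)^\chi$ by the image of $K$. Then $Q$ lies in $\MT$, and it is a quotient of a subobject of $L_{n+3}$. By Lemmas \ref{lemm: natural} and \ref{lemm: theta}, $Q^\natural$ is a subquotient of $B_{2,n}^\natural$. We check that $Q$ satisfies the hypothesis of Lemma \ref{lemm: separating}.

Let $j\leq k$ and $0\neq u\in U_j$. Let
\[C_2\xrightarrow{d'}C_1\xrightarrow{d}C_0\]
be the end of the Koszul complex of $\omega\langle I_n\rangle_{\lim}$ in Tate degree $j$. We consider $u$ as a map from $(\omega_0\langle I_n\rangle_{\lim})^\chi$ to $C_0$, and we shift the length filtration of its source by $l(u)$. The graded source is $A_n^\chi$. The rank of a filtered map is at least that of the associated graded map, so Proposition \ref{prop: lower} gives
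\[\dim(\on{im}d+\on{im}u)\geq\rk(\gr d)+c\,3^n.\]
For the same reason,
\[\rk d\leq\dim C_1-\rk(\gr d')=\rk(\gr d)+h_1,\]
where $h_1$ is the dimension of $H_1(\fn^-;R_n^\ff)$ in Tate degree $j$. As a representation of $\mathfrak{sp}(H)$, the space $R_n^\ff$ is a direct summand of $\gr\omega\langle\mathcal{H}_n\rangle_{\lim}$. So $h_1$ is small by Proposition \ref{prop: upper}.

The object $K$ is an iterated extension of subquotients of the $\on{E}^2_{p,q}$ with $p\geq2$. The homology of a filtered complex is bounded by that of its associated graded, so $\dim\omega_j\langle K\rangle$ is small as well. Altogether, the map $u:\omega_0\langle Q\rangle\to\omega_j\langle Q\rangle$ has rank at least $c\,3^n-o(3^n)$, uniformly in $u$.

Under the diagonal torus of $\mathrm{GL}(\ff_1)$, the object $\langle Q\rangle$ is the sum of $\binom{n+2}{2}$ weight spaces, each of which is a direct summand of $Q$. The rank of $u$ on $\omega_0Q$ thus tends to infinity with $n$, uniformly in $u$. This proves the first statement, and the second follows from Lemma \ref{lemm: universal}.
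\end{proof}

\begin{rem}\label{rem: genus one}
Genus two is the first genus in which extensions occur. Indeed, $\M_{1,n}$ is the complement of a union of abelian subschemes in a fibre power of the universal elliptic curve. Multiplication by $2$ is proper and preserves this union, so it acts on $H_c^*(\M_{1,n})$. It acts by $2^m$ on the weight $m$ quotient of the cohomology of the fibres. The generalized eigenspace for $2^m$ is an extension of a group $H^1_c(\M_{1,1},\VV)$ by a group $H^2_c(\M_{1,1},\VV')$, where $\VV$ and $\VV'$ are sums of twisted symmetric powers of the standard variation and are pure of weight $m$. The subobject is pure of weight $m+2$ and the quotient has smaller weights, so this extension splits. The quotient splits by the Manin--Drinfeld theorem.
\end{rem}

\section{Removing the marked points}

\subsection{The Getzler--Kapranov model}

The weight spectral sequence of $\M_{g,n}$ reads
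\[\on{E}_1^{p,q}=\bigoplus_{\Gamma}\big(H^q(\Mb_\Gamma)\otimes\det E(\Gamma)\big)_{\on{Aut}\Gamma}\implies H^{p+q}_c(\M_{g,n}),\]
where $\Gamma$ runs over the stable graphs with $p$ edges. Its differential splits vertices and pulls back the decorations, and $\on{E}_2^{p,q}=\gr_q^WH_c^{p+q}$. For each $\Gamma$ the gravity composition
\[\bigotimes_vH^*_c(\M_{g_v,n_v})\otimes\det E(\Gamma)\to H_c^{*+p}(\M_{g,n})\]
is a morphism of mixed Hodge structures. It is dual to the iterated residue, and on $\on{E}_1$ it is given by inserting graphs into vertices. We refer to \cite{GK98} and \cite[\S2]{PW21} for these facts.

In particular, $W_0H_c^{3g-3+n}(\M_{g,n})$ is spanned by connected trivalent graphs of genus $g$ with $n$ legs, oriented by an ordering of their inner edges. The relations are the IHX relation and the vanishing of graphs with a loop. We denote by $\mathscr{D}(m)$ the analogous space of possibly disconnected graphs with $m$ legs, each component having at least one vertex.

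Let $D$ be such a graph, and let $D_i$ be obtained by attaching a new leg to the leg $i$, the new inner edge coming first. Then
\begin{equation}\label{eqn: invariance}
\sum_iD_i=0,
\end{equation}
where $i$ runs over the legs of one component. Indeed, attach the new leg to each vertex of this component and add up the resulting IHX relations. The terms in which the new leg lies on an inner edge cancel in pairs.

\subsection{Holomorphic forms of top degree}

Let $\gamma\geq3$, $d=3\gamma-3$ and $r=d+m$. For a partition $\lambda$ of $m$ with $\gamma$ parts, we denote by $\Omega_\lambda$ the $[\lambda]$-isotypic component of $H^r(\Mb_{\gamma,m},\OO)\otimes\sgn$. The next lemma extends part of the description of holomorphic forms in genus two given in \cite{CLPW25}.

\begin{lemm}\label{lemm: forms}
\begin{enumerate}
\item If $\lambda_\gamma$ is large enough in terms of $\gamma$ and $\lambda_1-\lambda_\gamma$, then $\Omega_\lambda\neq0$.
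\item Assume that $\lambda_\gamma>\gamma$. Then $H^r(\Mb_{\gamma,m+1},\OO)$ is spanned by pullbacks along the $m+1$ forgetful maps, together with classes whose restriction to every divisor where two marked points collide has no component in $\Omega_\lambda$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\EE$ be the Hodge bundle on $\Mb_\gamma$. It is nef and its determinant is big. The map $\pi:\Mb_{\gamma,m}\to\Mb_\gamma$ is an iterated universal curve, so $R^*\pi_*\OO=(\OO\oplus\EE^\vee[-1])^{\otimes m}$. The multiplicity space of $\Omega_\lambda$ is thus $H^d(\Mb_\gamma,S^\lambda\EE^\vee)$, which is dual to $H^0(\Mb_\gamma,K\otimes S^\lambda\EE)$. The generic curve has no automorphisms, so a fixed non-zero vector bundle has sections after tensoring with any large power of $\det\EE$. This proves (1).

For (2), the Leray spectral sequence shows that the quotient of $H^r(\Mb_{\gamma,m+1},\OO)$ by the pullbacks embeds in
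\[\bigoplus_{|\nu|=m+1}H^{d-1}(\Mb_\gamma,S^\nu\EE^\vee)\otimes[\nu]\otimes\sgn.\]
The bundle $K\otimes S^\nu\EE$ is the derived direct image, from the flag bundle of $\EE$, of the canonical bundle twisted by the line bundle of weight $\nu+(\gamma-1,\gamma-3,\ldots,1-\gamma)$. If $\nu_\gamma\geq\gamma$, this line bundle is nef and big. The Kawamata--Viehweg theorem, applied on a finite cover by a smooth projective variety \cite{Loo94}, then gives $H^{d-1}(\Mb_\gamma,S^\nu\EE^\vee)=0$.

An equivariant complement to the pullbacks therefore only involves partitions with $\nu_\gamma<\gamma$. Restriction to a divisor where two points collide is equivariant for the group $\Sigma_{m-1}$ that permutes the other points. By the branching rule, $[\nu]$ and $[\lambda]$ have no common constituent for this group.
\end{proof}

We now cut graphs open at a distinguished vertex, as in \cite{PW24,CLPW24}. Consider the part of Hodge type $(0,r)$ of the term $\on{E}_1^{3g-3-r,r}$ for $\M_g$.

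\begin{cons}
We define a linear map $\Lambda$ from this space to $(\Omega_\lambda\otimes\mathscr{D}(m))_{\Sigma_m}$. Suppose that a graph has a vertex of genus $\gamma$ and valence $m$ without loops, and that all its other vertices are trivalent of genus zero. We order the edges so that the $m$ edges at the special vertex come first. We then remove this vertex, and we project its decoration to $\Omega_\lambda$. On all other graphs, $\Lambda$ is zero.
\end{cons}

\begin{lemm}\label{lemm: cycle}
If $\lambda_\gamma>\gamma$, then $\Lambda$ vanishes on coboundaries.
\end{lemm}

\begin{proof}
We only need to consider the coboundary of a graph that is obtained from one in the support of $\Lambda$ by contracting an edge. If this edge does not meet the special vertex, the coboundary is sent to a defining relation of $\mathscr{D}(m)$.

Otherwise the special vertex has $m+1$ half-edges. The relevant terms of the coboundary are those in which two of them are moved to a new trivalent vertex. By Lemma \ref{lemm: forms}, we may assume that the decoration is the pullback of a class $\alpha\in H^r(\Mb_{\gamma,m},\OO)$ along the map that forgets a half-edge $\epsilon$. A pair that does not contain $\epsilon$ gives zero, since $\alpha$ vanishes on the boundary of $\Mb_{\gamma,m}$ for dimension reasons. A pair $\{\epsilon,i\}$ gives the decoration $\alpha$. Up to a global sign, we thus obtain $\alpha$ tensored with the sum over $i$ of the graphs in which the leg $\epsilon$ of the cut graph is attached to the leg $i$.

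We group these terms according to the component of the cut graph that contains $i$. If this component does not contain $\epsilon$, their sum is obtained from \eqref{eqn: invariance} by gluing the new leg to $\epsilon$. If it contains $\epsilon$, the same holds except that the term $i=\epsilon$ is missing, and this term has a loop. Finally, the component may be a single edge, coming from a loop at the special vertex. We then get either two terms with opposite orientations or one graph with a loop. In all cases the sum is zero.
\end{proof}

\subsection{Closing the legs}

\begin{prop}\label{prop: closing}
Let $n\geq1$. For all large $g$, there is a non-zero pure Hodge structure $S$ such that $S\otimes B_{2,n}^\natural$ is a subquotient of $B_{g,0}$.
\end{prop}

\begin{proof}
Choose $\gamma\in\{n+2,n+3\}$ so that $g=\gamma+n+1+2p$ for an integer $p$. Put $m=n+3p$ and $r=3\gamma-3+m$. We use the stable graph of genus $g$ in which a vertex of genus $\gamma$ is joined by $n$ edges to a vertex of genus two, and by three edges to each of $p$ vertices of genus zero. Its automorphism group is $\Sigma_n\times(\Sigma_3\wr\Sigma_p)\subset\Sigma_m$, and it defines a gravity composition
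\begin{equation}\label{eqn: composition}
\big(H_c^r(\M_{\gamma,m})\otimes\sgn\otimes H_c^{n+3}(\M_{2,n})\big)_{\Sigma_n\times(\Sigma_3\wr\Sigma_p)}\to H_c^{3g-3}(\M_g).
\end{equation}

We first choose a partition. For a cubic form in $\gamma$ variables, let $\delta_i$ be the discriminant of its restriction to the first $i$ variables. It is a highest weight vector of $\Sym(\Sym^3\Q^\gamma)$, whose weight is a positive multiple of $(1^i)$, and $\delta_1$ has degree one. For large $p$, there is a product
\[\delta_1^a\,\delta_2\cdots\delta_{\gamma-1}\,\delta_\gamma^b,\qquad 1\leq a\leq\deg\delta_\gamma,\quad b\geq1,\]
of degree $p$. Its weight $\mu$ has $\gamma$ distinct parts, and by Schur--Weyl duality $[\mu]$ has a non-zero vector fixed by $\Sigma_3\wr\Sigma_p$. We put $\lambda=\mu+(1^n)$. The boxes of $\lambda/\mu$ lie in distinct rows and distinct columns. Hence the coinvariants of $[\lambda]$ under $\Sigma_3\wr\Sigma_p$ contain the regular representation of $\Sigma_n$. As $g$ grows, $\lambda_1-\lambda_\gamma$ stays bounded and $\lambda_\gamma$ tends to infinity. So Lemmas \ref{lemm: forms} and \ref{lemm: cycle} apply.

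Let $E$ be the multiplicity space of $[\lambda]$ in $H_c^r(\M_{\gamma,m})\otimes\sgn$. It has weights $\leq r$. Its graded piece of type $(0,r)$ is the multiplicity space of $\Omega_\lambda$, which is non-zero. A copy of the regular representation exhibits $E\otimes H_c^{n+3}(\M_{2,n})$ as a direct summand of the source of \eqref{eqn: composition}. We get a morphism of mixed Hodge structures
\[\iota:E\otimes H_c^{n+3}(\M_{2,n})\to H_c^{3g-3}(\M_g).\]

The graded piece of type $(0,r)$ of its source is the sum of the spaces $E^{0,r-i}\otimes H_c^{n+3}(\M_{2,n})^{0,i}$. The map $\Lambda\iota$ vanishes on the terms with $i>0$, because the vertex of genus $\gamma$ is then replaced by graphs that have edges. It is injective on the term with $i=0$. Indeed, the graphs made of $p$ tripods and one component of genus two span a direct summand of $\mathscr{D}(m)$, and this summand is induced from the representation $W_0H_c^{n+3}(\M_{2,n})$ of $\Sigma_n\times(\Sigma_3\wr\Sigma_p)$.

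We now dualize. Let $J\subset E^\vee\otimes B_{2,n}$ be the image of $B_{g,0}$ under the transpose of $\iota$. Let $S$ be the smallest subobject of the pure Hodge structure $W_{-r}E^\vee$ whose complexification contains the part of type $(0,-r)$. We have just seen that the complexification of $\gr^W_{-r}J$ contains the tensor product of this part with $\gr^W_0B_{2,n}$. Since $\gr_0^WB_{2,n}$ is a sum of copies of $\Q(0)$, it follows that $\gr^W_{-r}J$ contains $S\otimes\gr_0^WB_{2,n}$. By Lemma \ref{lemm: natural}, applied to $J\cap(S\otimes B_{2,n})$, the object $J$ contains $S\otimes B_{2,n}^\natural$.
\end{proof}

\begin{theo}\label{theo: unmarked}
Let $M\in\MT$. For all large $g$, there is a non-zero pure Hodge structure $S$ such that $M\otimes S$ is a subquotient of $H^{3g-3}(\M_g)$.
\end{theo}

\begin{proof}
By Lemma \ref{lemm: universal} and Theorem \ref{theo: genus two}, a Tate twist of $M$ is a subquotient of $B_{2,n}^\natural$ for some $n$. We apply Proposition \ref{prop: closing} and absorb the twists in $S$.
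\end{proof}

\begin{rem}
Apply the theorem to $M\oplus\Q(0)$. Both $M\otimes S$ and $S$ are then subquotients of $H^{3g-3}(\M_g)$, so $M$ lies in the Tannakian category generated by this group. Since $S$ is polarizable, a Tate twist of $M$ itself is a subquotient of $H^{6g-6}(\M_g\times\M_g)$.
\end{rem}

\end{document}
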